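\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\op}{\mathrm{op}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title{Mixing masas that absorb amenable subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cameron, Fang and Mukherjee showed that a mixing subalgebra contains the normalizer of each of its diffuse subalgebras. Amenable absorption is a much stronger hereditary property, which has been established in factors with some free or hyperbolic structure. We show that no such structure is needed. Every separable, nonamenable, weakly exact ${\rm II}_1$ factor has a mixing masa $A$ that contains every amenable subalgebra having diffuse intersection with $A$. This covers the factors of all nonamenable i.c.c.\ linear groups, as well as their tensor products with one another and with the hyperfinite factor. In the hyperfinite ${\rm II}_1$ factor, the same construction gives a mixing masa which has diffuse intersection with no proper subfactor.
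\end{abstract}

\section{Introduction}

Mixing for abelian subalgebras of finite von Neumann algebras goes back to Jolissaint and Stalder~\cite{JS}, and the general theory is due to Cameron, Fang and Mukherjee~\cite{CFM}. A subalgebra $A\subset M$ is \emph{mixing} if
\[
\lim_{k\to\infty}\|\E_A(xv_ky)\|_2=0,\qquad x,y\in M\ominus A,
\]
for every sequence of unitaries $v_k\in A$ tending weakly to $0$. By \cite[Theorem 4.1]{CFM}, this is a hereditary form of singularity: if $A_0\subset A$ is diffuse and $yA_0y^*\subset A$, then $y\in A$.

One can ask $A$ to absorb more than normalizers. We say that $A$ has the \emph{amenable absorption property} if every amenable subalgebra $N\subset M$ with $N\cap A$ diffuse is contained in $A$. For diffuse amenable $A$, this means that $A$ is the unique maximal amenable extension of each of its diffuse subalgebras. Mixing does not imply it. Popa~\cite{Po3} found mixing masas in every separable ${\rm II}_1$ factor, but his masas lie in hyperfinite subfactors.

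The subject began with Popa's proof~\cite{Po1} that the generator masa of a free group factor is maximal amenable. This answered Kadison's question whether every self-adjoint operator lies in a hyperfinite subfactor. Popa expected that every diffuse amenable algebra occurs as a maximal amenable subalgebra of every nonamenable ${\rm II}_1$ factor; see the introduction of~\cite{Sh}. Shen~\cite{Sh} gave abelian examples in McDuff factors, and Boutonnet and Carderi~\cite{BCa} gave examples in factors of higher rank lattices.

Absorption has been proved for free products~\cite{Ho,BH}, for the radial and cup masas~\cite{We,BW}, and recently for maximal amenable subgroups of hyperbolic groups~\cite{ACFI}. In the free group factors it holds for all maximal amenable subalgebras, by the solution of the Peterson--Thom conjecture~\cite{PT,Ha,BC,BoC}. Each of these results depends on a particular model of the factor.

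Our theorem assumes only Kirchberg's weak exactness, which holds whenever $M$ has a weakly dense exact $C^*$-subalgebra.

\begin{Theorem}\label{T:main}
Let $M$ be a separable weakly exact ${\rm II}_1$ factor. Then $M$ contains a mixing masa $A$ with the following property. If $N\subset M$ is an amenable von Neumann subalgebra and $N\cap A$ is diffuse, then there are projections $z_0,z_1,\ldots\in A\cap Z(N)$, possibly zero, with sum $1$, such that
\[
Nz_0\subset A,\qquad Nz_i=z_iMz_i\quad(i\geq1).
\]
In particular:
\begin{enumerate}
\item if $M$ is not amenable, then $A$ has the amenable absorption property;
\item if $M$ is hyperfinite, then no proper subfactor of $M$ has diffuse intersection with $A$.
\end{enumerate}
\end{Theorem}

For weakly exact factors, the first statement confirms the abelian case of Popa's expectation in a hereditary form. The second applies to all subfactors, since every subalgebra of the hyperfinite factor is amenable. It may be compared with the maximal subalgebras obtained by Jiang and Skalski~\cite{JiS} from prime actions.

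As in~\cite{Po3}, the masa is built from an increasing sequence of finite dimensional algebras. The difficulty is that a diffuse subalgebra of the limit can be spread thinly over infinitely many stages, so no estimate at a single stage detects it. We therefore control, at each stage, a tensor norm in the amalgamated free product that models all later stages at once. Only one atom is refined at a time. When two orthogonal corners are compared, one of them thus stays fixed, and weak exactness allows us to pass to the limit in the other. The use of tensor norms for absorption is inspired by Hayes~\cite{Ha}.

Section~\ref{S:matrix} collects facts on matrix subfactors. In particular, it shows that nonamenability is witnessed, with an absolute constant, by one matrix subfactor and one unitary.

In Section~\ref{S:free} we construct asymptotically free refinements which are also maximal abelian in matrix algebras.

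Section~\ref{S:coupling} contains the main estimate, Theorem~\ref{T:step}. This is the only place where weak exactness is used.

The masa is constructed in Section~\ref{S:masa}. We show first that an amenable algebra meeting $A$ diffusely either lies in $A$ or contains a corner of $A$. We then determine the amenable algebras that contain $A$. Section~\ref{S:further} gives examples and consequences.

We end with conventions and standard facts. Throughout, $M$ is a separable ${\rm II}_1$ factor with trace $\tau$, and $(M)_1$ is its unit ball. Subalgebras are unital, and $p^\perp=1-p$. A \emph{matrix subfactor} is a subalgebra isomorphic to some $M_n(\cc)$. A \emph{partition} in $M$, or in a corner of $M$, is a finite dimensional abelian subalgebra whose atoms have rational trace. We write $\otimes$ for the minimal tensor product when $C^*$-algebras are concerned.

By Connes' theorem~\cite{Co}, an amenable subalgebra $N$ is approximately finite dimensional, and
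\[
\varphi_N(a\otimes b^\op)=\tau(\E_N(a)b)
\]
defines a state on $M\otimes M^\op$. A nonamenable ${\rm II}_1$ factor has unitaries $u_1,\ldots,u_m$ with $\|\sum u_c\otimes(u_c^*)^\op\|<m$. Taking products, we may replace this bound by $m/10$.

We also use transitivity of freeness~\cite{NSS}. Suppose that $D\subset D_1$ and $D\subset Y_0\subset Y$. If $X,Y$ are free over $D_1$, and $D_1,Y_0$ are free over $D$, then $X,Y_0$ are free over $D$.

\section{Matrix subfactors of a ${\rm II}_1$ factor}\label{S:matrix}

\begin{Lemma}\label{L:approx}
Let $N\subset M$ be amenable, $B\subset N$ a partition, $X\subset N$ a finite set and $\epsilon>0$. There is a matrix subfactor $F$ of $M$ containing $B$ such that $\|x-\E_F(x)\|_2<\epsilon$ for $x\in X$.
\end{Lemma}
\begin{proof}
Choose a finite dimensional subalgebra of $N$ that approximates $X$ and the atoms of $B$ very closely. It lies in a hyperfinite subfactor $R_0$ of $M$. The atoms of $B$ are close to mutually orthogonal projections of $R_0$ with the same traces. After conjugating $R_0$ by a unitary close to $1$ in $\|\cdot\|_2$, we may thus assume that $B\subset R_0$. As the traces are rational, $B$ lies in a matrix subfactor of $R_0$. This is the first term of an increasing sequence of matrix subfactors generating $R_0$.
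\end{proof}

The next lemma is essentially due to Christensen~\cite{Chr}. What matters is that its constant does not depend on the size of $F$.

\begin{Lemma}\label{L:chr}
Let $F$ be a matrix subfactor and $R_0$ a ${\rm II}_1$ subfactor of $M$, with $\|a-\E_{R_0}(a)\|_2\leq\delta$ for all $a\in(F)_1$. Then $wFw^*\subset R_0$ for some unitary $w\in M$ with $\|w-1\|_2\leq30\delta$.
\end{Lemma}
\begin{proof}
Put $e=e_{R_0}$ and work in the type II factor $\langle M,e\rangle$, with its canonical trace. The average $h=\int_{\mathcal U(F)}ueu^*\,du$ commutes with $F$, and $\|h-e\|_{2,\Tr}\leq\sqrt2\delta$. The projection $q=1_{[1/2,1]}(h)$ therefore satisfies $\|q-e\|_{2,\Tr}\leq2\sqrt2\delta$ and $|\Tr(q)-1|\leq8\delta^2$. By adding or removing a projection that commutes with $F$, we arrange that $\Tr(q)=1$ and $\|q-e\|_{2,\Tr}\leq6\delta$.

Extend the polar part of $qe$ to a partial isometry $V$ from $e$ to $q$. Then $\|V-e\|_{2,\Tr}\leq6\delta$. The formula $\theta(a)e=V^*aV$ defines a unital embedding $\theta:F\to R_0$, with $\|\theta(a)-a\|_2\leq13\delta$ on $(F)_1$.

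The element $b=\int\theta(u)u^*\,du$ intertwines the identity of $F$ with $\theta$. Since $M$ is a factor, its polar part extends to a unitary intertwiner $w$. Finally $\|w-1\|_2\leq2\|b-1\|_2\leq26\delta$.
\end{proof}

\begin{Proposition}\label{P:gap}
Every nonamenable separable ${\rm II}_1$ factor $M_1$ has a matrix subfactor $Q$ and a unitary $u$ with the following property. For no $d\geq1$ is there an amenable subalgebra $N\subset M_d(\cc)\otimes M_1$ such that
\[
\|a-\E_N(a)\|_2\leq10^{-3}\quad\text{for all }a\in(M_d(\cc)\otimes Q)_1\cup\{1\otimes u\}.
\]
\end{Proposition}
\begin{proof}
Take unitaries $u_c\in M_1$ with $\|\sum_{c=1}^mu_c\otimes(u_c^*)^\op\|\leq m/10$. For amenable $N_0\subset M_1$, put $\sigma(N_0)=\sum_c\|\E_{N_0}(u_c)\|_2^2$. Applying the state $\varphi_{N_0}$ shows that $\sigma(N_0)\leq m/10$.

By Lemma~\ref{L:approx}, there is a matrix subfactor $Q$ for which $\sigma(Q)$ is within $1/10$ of the supremum of $\sigma$. One of the unitaries, say $u$, satisfies $\|\E_Q(u)\|_2^2\leq1/10$. Every term of $\sigma$ increases with the algebra. Hence
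\begin{equation}\label{E:gap}
\|\E_{N_0}(u)\|_2^2\leq1/5\quad\text{for every amenable }N_0\text{ with }Q\subset N_0\subset M_1.
\end{equation}

Suppose that $N$ is as in the statement, and put $\delta=10^{-3}$. By Lemma~\ref{L:approx} and compactness, some hyperfinite subfactor $R_0$ satisfies the same inequalities with $2\delta$. Lemma~\ref{L:chr} gives a unitary $w$ with $\|w-1\|_2\leq60\delta$ and $w^*R_0w\supset M_d(\cc)\otimes Q$. Then $w^*R_0w=M_d(\cc)\otimes N_0$ with $N_0\supset Q$ amenable, and $u$ is within $122\delta$ of $N_0$. This contradicts~\eqref{E:gap}.
\end{proof}

Let $\HH$ be a Hilbert $M$-bimodule and $F$ a subfactor of $M$. We write $\HH^F$ for the space of vectors commuting with $F$. The map $a\otimes\zeta\mapsto a\zeta$ is an $F$-bimodular isometry from $L^2(F)\otimes\HH^F$ into $\HH$. It is onto when $F$ is a matrix subfactor.

\begin{Lemma}\label{L:groth}
Let $C$ be a finite dimensional abelian algebra with atoms $c_j$, and let $T:C\to F$ be linear. If $\zeta_j\in\HH^F$ and $\|\zeta_j\|\leq1$, then
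\[
\Big\|\sum_jT(c_j)\zeta_j\Big\|\leq2\sup_{c\in(C)_1}\|T(c)\|_2.
\]
\end{Lemma}
\begin{proof}
The square of the left side is $\sum_{j,l}\langle T(c_j),T(c_l)\rangle\langle\zeta_j,\zeta_l\rangle$. Apply Grothendieck's inequality, whose constant is less than $2$.
\end{proof}

\section{Asymptotically free refinements}\label{S:free}

\begin{Definition}
Let $r\in M$ be a nonzero projection. A sequence of partitions $C_k\subset rMr$ is \emph{asymptotically free} if, for every free ultrafilter $\omega$, the algebra $\prod_\omega C_k$ is free from $rMr$ in $(rMr)^\omega$.
\end{Definition}

The dimensions of the $C_k$ may grow, and the whole ultraproduct is required to be free. The counting argument in the next proof is of the kind used in~\cite{Vo,JK}.

\begin{Lemma}\label{L:exist}
Let $F$ be a matrix subfactor of $M$ and $r\in F$ a nonzero projection. There are matrix subfactors $F_k\supset F$, with $\dim F_k\to\infty$, and masas $C_k$ of $rF_kr$ which form an asymptotically free sequence.
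\end{Lemma}
\begin{proof}
Write $M=F\otimes M_1$. By~\cite{Po2}, the ultrapower of $M_1$ contains a Haar unitary free from $M_1$. Conjugating a copy of $M_k(\cc)$ by representatives of this unitary, we can make it as nearly free as we wish from any finite subset of $M_1$. Its unit ball is compact, so we obtain copies $L_k\subset M_1$ of $M_k(\cc)$ such that $\prod_\omega L_k$ is free from $M_1$ for every $\omega$. Put $F_k=F\otimes L_k$.

Let $\Delta_k$ be a masa of $rF_kr$, and let $U$ be Haar distributed in the unitary group of $rF_kr$. Fix elements $g_1,\ldots,g_n\in rFr$ of trace zero. For contractions $c_1,\ldots,c_n\in\Delta_k$ of trace zero, consider
\[
\tau(Uc_1U^*g_1\cdots Uc_nU^*g_n).
\]
By Voiculescu's asymptotic freeness theorem, its mean tends to $0$, uniformly in the $c_i$. By concentration of measure, it deviates from its mean by more than $\epsilon$ with probability at most $2e^{-\kappa k^2}$, where $\kappa>0$ does not depend on $k$ or the $c_i$. Both facts can be found in~\cite{AGZ}.

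The tuples $(c_i)$ have an $\epsilon$-net in operator norm with $e^{O(k)}$ points. So the supremum over all tuples tends to $0$ in probability. A diagonal argument gives unitaries $U_k$ such that, for $C_k=U_k\Delta_kU_k^*$, the algebra $\prod_\omega C_k$ is free from $rFr$ for every $\omega$.

Finally, $rFr\otimes\prod_\omega L_k$ and $rMr=rFr\otimes M_1$ are free over $rFr$. Transitivity finishes the proof.
\end{proof}

For a partition $B\subset M$, put
\[
\tilde B=B\otimes L^\infty[0,1],\qquad M_B=M*_B\tilde B.
\]
We think of $\tilde B$ as the masa we would obtain if all later refinements of $B$ were exactly free.

\begin{Lemma}\label{L:model}
Let $r$ be an atom of $B$, let $C_k\subset rMr$ be asymptotically free, and put $B^{(k)}=Br^\perp\oplus C_k$. Let $X$ be a countable subset of $\prod_\omega\tilde B^{(k)}$. Then the subalgebra of $\prod_\omega M_{B^{(k)}}$ generated by $M$ and $X$ has a trace preserving embedding into $M_B$ which is the identity on $M$ and maps $X$ into $\tilde B$.
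\end{Lemma}
\begin{proof}
The elements of $\prod_\omega B^{(k)}$ orthogonal to $B$ are the trace zero elements of $\prod_\omega C_k$. If $x\in M\ominus B$, then $rxr$ has trace zero. It follows from asymptotic freeness that $M$ and $\prod_\omega B^{(k)}$ are free over $B$.

Also, $M^\omega$ and $\prod_\omega\tilde B^{(k)}$ are free over $\prod_\omega B^{(k)}$. By transitivity, $M$ and $\prod_\omega\tilde B^{(k)}$ are free over $B$. The separable abelian algebra generated by $B$ and $X$ embeds into $\tilde B$ over $B$, and this embedding extends to the amalgamated free products.
\end{proof}

\section{Couplings of orthogonal corners}\label{S:coupling}

A von Neumann algebra $S$ is \emph{weakly exact}~\cite{Ki,Oz} if the following holds for every unital $C^*$-algebra $\mathcal B$ and closed ideal $J\subset\mathcal B$. Whenever a representation of $\mathcal B\otimes S$ is normal on $S$ and vanishes on $J\otimes S$, the induced representation of $(\mathcal B/J)\odot S$ is continuous for the minimal norm.

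Abelian algebras are weakly exact. The property passes to opposite algebras, to corners and to subalgebras with normal expectation \cite[Chapter 14]{BO}. It is also preserved by amalgamated free products~\cite{To}.

Let $P$ and $S$ be von Neumann algebras with faithful normal finite traces. A \emph{coupling} of $P$ and $S$ is a positive functional $\varphi$ on $P\otimes S^\op$ whose restrictions to $P$ and $S^\op$ are dominated by the traces. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E:cs}
|\varphi(a\otimes b^\op)|\leq\|a\|_2\|b\|_2.
\end{equation}

For a partition $B$ and a projection $p\in B$, let
\[
P_B=pMp*_{Bp}\tilde Bp,\qquad S_B=p^\perp Mp^\perp*_{Bp^\perp}\tilde Bp^\perp.
\]
We regard these as subalgebras of corners of $M_B$, with the traces they inherit from $M_B$.

\begin{Definition}
Let $D\subset B$ be partitions in $M$.
\begin{enumerate}
\item A \emph{mixing test} over $D$ is a pair $x,y\in M\ominus D$. Its value at $B$ is
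\[
\gamma(B)=\sup\{|\tau(cxvy)|:\ c,v\in(\tilde B)_1,\ \E_D(v)=0\}.
\]
\item A \emph{corner test} over $D$ consists of a projection $p\in D$ other than $0$ and $1$, elements $x\in pMp\ominus Dp$ and $y\in p^\perp Mp^\perp$, and an integer $t\geq1$. Its value at $B$ is
\[
\beta(B)=\sup|\varphi(\Theta(x\otimes y^\op)\Theta)|,\qquad\Theta=\sum_{\alpha=1}^tq_\alpha p\otimes(q_\alpha p^\perp)^\op.
\]
The supremum is over all couplings $\varphi$ of $P_B$ and $S_B$, and all projections $q_1,\ldots,q_t\in\tilde B$ with sum $1$ and $\E_D(q_\alpha)=1/t$.
\end{enumerate}
\end{Definition}

The initial values are given by the usual ping-pong argument in a free product.

\begin{Lemma}\label{L:base}
We have $\gamma(D)=0$ and $\beta(D)\leq2t^{-1/2}\|x\|\|y\|$.
\end{Lemma}
\begin{proof}
The first statement follows from freeness over $D$. For the second, let $\pi$ be the projection of $L^2(P_D)$ onto the closed span of the reduced words whose first letter lies in $pMp\ominus Dp$. Then
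\[
(1-\pi)x(1-\pi)=0,\qquad\pi q_\alpha p\,\pi=\pi/t.
\]
The second identity gives $(\pi\otimes1)\Theta(\pi\otimes1)=(\pi\otimes1)/t$, so that $\|(\pi\otimes1)\Theta\|\leq t^{-1/2}$. The first gives $x=x\pi+\pi x(1-\pi)$. Hence $\|\Theta(x\otimes y^\op)\Theta\|\leq2t^{-1/2}\|x\|\|y\|$.
\end{proof}

\begin{Theorem}\label{T:step}
Suppose that $M$ is weakly exact. Let $B\supset D$, let $r$ be an atom of $B$, and let $B^{(k)}=Br^\perp\oplus C_k$ with $C_k\subset rMr$ asymptotically free. Then all tests over $D$ satisfy
\[
\limsup_k\gamma(B^{(k)})\leq\gamma(B),\qquad\limsup_k\beta(B^{(k)})\leq\beta(B).
\]
\end{Theorem}
\begin{proof}
In each case, fix a free ultrafilter $\omega$ along which the upper limit is attained. For $\gamma$, apply Lemma~\ref{L:model} to sequences $(c_k)$ and $(v_k)$ which nearly attain the suprema.

For $\beta$, either $r\leq p$ or $r\leq p^\perp$. We treat the first case; the second is the same with the two tensor factors exchanged. Since $B^{(k)}p^\perp=Bp^\perp$, the algebra $S=S_{B^{(k)}}=S_B$ does not depend on $k$. It is weakly exact by the permanence properties above. Write $P_k=P_{B^{(k)}}$, and choose couplings $\varphi_k$ and projections $q_\alpha^k$ attaining $\beta(B^{(k)})$ within $1/k$.

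We first make the projections $f_\alpha^k=q_\alpha^kp^\perp$ converge. A trace preserving automorphism of $\tilde Bp^\perp$ that fixes $Bp^\perp$ extends to an automorphism of $S$ that fixes $p^\perp Mp^\perp$. Transporting $\varphi_k$ by such an automorphism, we may assume that $f_1^k,\ldots,f_t^k$ are consecutive intervals of $[0,1]$ over each atom of $Bp^\perp$. They then converge in $\|\cdot\|_2$ along $\omega$ to projections $f_\alpha\in\tilde Bp^\perp$, with sum $p^\perp$ and $\E_D(f_\alpha)=p^\perp/t$.

Let $\mathcal B$ be the $\ell^\infty$-product of the $P_k$, and let $J$ be the ideal of sequences with $\lim_\omega\|a_k\|_2=0$. The formula
\[
\varphi((a_k)\otimes b^\op)=\lim_\omega\varphi_k(a_k\otimes b^\op)
\]
defines a positive functional on $\mathcal B\otimes S^\op$. Its restrictions to the two factors are dominated by $\lim_\omega\tau$ and $\tau$. Its GNS representation therefore vanishes on $J\otimes S^\op$ and is normal on $S^\op$. By weak exactness, $\varphi$ induces a coupling of $\prod_\omega P_k$ and $S$.

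Let $e_\alpha=(q_\alpha^kp)_k$. By Lemma~\ref{L:model}, the algebra generated by $pMp$ and the $e_\alpha$ can be identified with a subalgebra of $P_B$, with $e_\alpha\in\tilde Bp$. Restrict $\varphi$ to this subalgebra and compose with the conditional expectation onto it. This gives a coupling $\psi$ of $P_B$ and $S_B$.

The projections $q_\alpha=e_\alpha+f_\alpha$ are admissible in the definition of $\beta(B)$. By~\eqref{E:cs},
\[
\lim_\omega\beta(B^{(k)})=\Big|\sum_{\alpha,\alpha'}\psi\big(e_\alpha xe_{\alpha'}\otimes(f_{\alpha'}yf_\alpha)^\op\big)\Big|\leq\beta(B).\qedhere
\]
\end{proof}

The next lemma shows what the tests control in an inductive limit.

\begin{Lemma}\label{L:limit}
Let $A$ be generated by an increasing sequence of partitions $B_n\supset D$.
\begin{enumerate}
\item For a mixing test over $D$, and $v\in(A)_1$ with $\E_D(v)=0$, we have $\|\E_A(xvy)\|_1\leq\sup_n\gamma(B_n)$.
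\item For a corner test over $D$, and an amenable $N\subset M$ with $N\cap A$ diffuse, we have $|\tau(\E_N(x)y)|\leq\sup_n\beta(B_n)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
1. For $c\in(A)_1$, approximate $c$ and $v$ by $\E_{B_n}(c)$ and $\E_{B_n}(v)$.

2. By Lyapunov's convexity theorem, the diffuse algebra $N\cap A$ contains projections $q_1,\ldots,q_t$ with sum $1$ and $\E_D(q_\alpha)=1/t$. Since they lie in $N$,
\[
\tau(\E_N(x)y)=\sum_{\alpha,\alpha'}\tau\big(\E_N(q_\alpha xq_{\alpha'})\,q_{\alpha'}yq_\alpha\big).
\]
Choose projections $q_\alpha^n\in\tilde B_n$ with sum $1$ and $\E_{B_n}(q_\alpha^n)=\E_{B_n}(q_\alpha)$. In $M_{B_n}$ we have
\[
\|q_\alpha^n-q_\alpha\|_2\leq2\|q_\alpha-\E_{B_n}(q_\alpha)\|_2\longrightarrow0.
\]
As $N$ is an amenable subalgebra of $M_{B_n}$, the state $\varphi_N$ restricts to a coupling of $P_{B_n}$ and $S_{B_n}$. Replacing $q_\alpha$ by $q_\alpha^n$ changes the sum above by $o(1)$, and the new sum has modulus at most $\beta(B_n)$.
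\end{proof}

\section{An absorbing masa}\label{S:masa}

In this section $M$ is weakly exact, and we prove Theorem~\ref{T:main}. Fix a sequence $(a_j)$ which is $\|\cdot\|_2$-dense in $(M)_1$.

\subsection{The construction}

Start with any partition $B_1$ having at least three atoms. We construct partitions $B_1\subset B_2\subset\cdots$ and let $A$ be the algebra they generate. The passage from $B_n$ to $B_{n+1}$ is \emph{round $n$}. It consists of one \emph{step} for each atom $r$ of $B_n$. In this step $\cc r$ is replaced by a term $C_r$ of a sequence given by Lemma~\ref{L:exist}. The requirements below all hold for sufficiently late terms of that sequence, so they are compatible.

At the start of round $n$ we open finitely many tests over $B_n$. They are the mixing tests
\[
\big(a_j-\E_{B_n}(a_j),\ a_l-\E_{B_n}(a_l)\big)
\]
and the corner tests
\[
\big(p,\ pa_jp-\E_{B_n}(pa_jp),\ p^\perp a_lp^\perp,\ n\big),
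\]
where $j,l\leq n$ and $p\neq0,1$ is a projection in $B_n$. In the $s$-th step of the whole construction, we require that the value of every test opened so far increase by at most $2^{-s}$. Theorem~\ref{T:step} allows this. By Lemma~\ref{L:base}, the tests opened in round $n$ then satisfy
\begin{equation}\label{E:tests}
\sup_{m\geq n}\gamma(B_m)\leq2^{1-n},\qquad\sup_{m\geq n}\beta(B_m)\leq4n^{-1/2}+2^{1-n}.
\end{equation}

Each round also treats a \emph{task}. A task consists of mutually orthogonal nonzero projections $p_0,p_1,p_2$ in one of the $B_m$, together with elements $x_i=p_ia_{j_i}p_0$ for $i=1,2$. The task of round $n$ must have $p_i\in B_n$. There are countably many tasks, and we arrange that each is treated in infinitely many rounds. With $\mu=(n\dim B_n)^{-2}$, round $n$ proceeds as follows.

\begin{itemize}
\item[(a)] Choose a matrix subfactor $F\supset B_n$ for which $\sum_i\|x_i-\E_F(x_i)\|_2$ is within $1/n$ of its infimum over all such subfactors. If $M$ is amenable, require also that $\|a_j-\E_F(a_j)\|_2\leq1/n$ for $j\leq n$.

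\item[(b)] Refine, one after another, the atoms of $B_n$ that are not under $p_1+p_2$, into atoms of trace at most $\mu$. Each time, apply Lemma~\ref{L:exist} to the current $F$, and then replace $F$ by the chosen $F_k$. From now on $F$ is the last of these subfactors. Put $\tilde x_i=\E_F(x_i)\in p_iFp_0$. Let $\mathcal P\subset F$ be the set of new atoms under $p_0$.

\item[(c)] If $M$ is not amenable, apply Proposition~\ref{P:gap} to $F'\cap M$, obtaining a matrix subfactor $Q_1$ and a unitary $u$. Choose a matrix subfactor $Q_2$ of $F'\cap M$ with $\|u-\E_{Q_2}(u)\|_2\leq1/n$. If $M$ is amenable, put $Q_1=Q_2=\cc$.

\item[(d)] For $i=1,2$, refine the atoms $r\leq p_i$ of $B_n$ one after another, applying Lemma~\ref{L:exist} to $F\vee Q_i$ each time. Thus $C_r$ is a masa of $rK_rr$ for some matrix subfactor $K_r\supset F\vee Q_i$. Require that the atoms of $C_r$ have trace at most $\mu$, and that
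\begin{equation}\label{E:pave}
\Big\|\sum_{f\in\mathcal P}f\tilde x_i^*c\,\tilde x_if\Big\|_2\leq2\sqrt\mu\qquad\text{for }c\in(C_r)_1\text{ with }\tau(c)=0.
\end{equation}
\end{itemize}

To see that~\eqref{E:pave} holds for late terms, put $y_f=r\tilde x_if\tilde x_i^*r$. The square of the left side is $\sum_f\tau(c^*y_fcy_f)$. By asymptotic freeness, the upper limit of its supremum over $c$ is at most $\sum_f\tau(y_f)^2/\tau(r)$. This is at most $\mu$, because $\tau(y_f)\leq\mu$ and $\sum_f\tau(y_f)\leq\tau(r)$.

\subsection{Amenable algebras meeting $A$ diffusely}

\begin{Proposition}\label{P:disjoint}
The algebra $A$ is a mixing masa. Moreover, let $N\subset M$ be amenable with $N\cap A$ diffuse, and let $p$ be a projection in $\bigcup_nB_n$. Then
\begin{equation}\label{E:disjoint}
\tau(\E_N(x)y)=0\qquad\text{for }x\in pMp\ominus Ap,\ y\in p^\perp Mp^\perp.
\end{equation}
\end{Proposition}
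\begin{proof}
The traces of the atoms tend to $0$, so $A$ is diffuse. Let $(v_k)$ be a bounded weakly null sequence in $A$, and let $x,y\in(M\ominus A)_1$. Then $\|\E_{B_n}(v_k)\|\to0$ for each $n$. The pair $(x,y)$ is approximated in $\|\cdot\|_2$ by mixing tests opened in arbitrarily late rounds. Lemma~\ref{L:limit} and~\eqref{E:tests} give $\|\E_A(xv_ky)\|_1\to0$, and hence $\|\E_A(xv_ky)\|_2\to0$. So $A$ is mixing.

By \cite[Theorem 4.1]{CFM}, we have $A_0'\cap M=A$ for every diffuse subalgebra $A_0\subset A$. In particular $A$ is a masa.

Now apply Lemma~\ref{L:limit} to the corner test with data $p,j,l$ opened in round $n$, and let $n\to\infty$. By~\eqref{E:tests}, the identity~\eqref{E:disjoint} holds for $x=pa_jp-\E_A(pa_jp)$ and $y=p^\perp a_lp^\perp$. The general case follows by density.
\end{proof}

The central decomposition in the next statement is obtained as in~\cite{Jo}. The new point is the inclusion $Az_i\subset N$.

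\begin{Proposition}\label{P:structure}
Let $N\subset M$ be amenable with $N\cap A$ diffuse. There are projections $z_0,z_1,\ldots\in A\cap Z(N)$ with sum $1$ such that $Nz_0\subset A$, and such that each nonzero $Nz_i$ with $i\geq1$ is a ${\rm II}_1$ factor containing $Az_i$.
\end{Proposition}
\begin{proof}
We have $Z(N)\subset(N\cap A)'\cap M=A$. Let $z_0$ be the support of the diffuse part of $Z(N)$, and let $z_1,z_2,\ldots$ be its atoms. The algebra $Nz_0$ commutes with the diffuse subalgebra $Z(N)z_0\oplus Az_0^\perp$ of $A$, so $Nz_0\subset A$. For $i\geq1$, the factor $Nz_i$ contains $(N\cap A)z_i$, so it is of type ${\rm II}_1$.

Fix $i\geq1$ and a projection $p\in\bigcup_nB_n$. Put $h=\E_N(p)$ and $h'=1-h$. If $z_ihh'=0$, then $\|\E_N(pz_i)\|_2=\|pz_i\|_2$, and so $pz_i\in N$. It is therefore enough to rule out $z_ihh'\neq0$.

If $z_ihh'\neq0$, it has a nonzero spectral projection $g\leq z_i$ with $hh'g\geq\kappa g$ for some $\kappa>0$. Let $f\leq g$ be any projection in $N$. The Schwarz inequality gives $\E_N(pfp)\geq hfh$ and $\E_N(p^\perp fp^\perp)\geq h'fh'$. Hence
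\[
\tau\big(\E_N(pfp)\,p^\perp fp^\perp\big)\geq\tau(hfh\,h'fh')=\|fhh'f\|_2^2\geq\kappa^2\tau(f).
\]
By~\eqref{E:disjoint}, we may replace $pfp$ on the left by $\E_A(pfp)=p\,\E_A(f)$. The left side is thus at most $\|\E_A(f)\|_2\|f\|_2$. We conclude that
\begin{equation}\label{E:lower}
\|\E_A(f)\|_2^2\geq\kappa^4\tau(f)\qquad\text{for all projections }f\leq g\text{ in }N.
\end{equation}

Choose a unital copy of $M_k(\cc)$ in $gNg$. Since $A$ is abelian, $\E_A$ is given on this copy by $a\mapsto\Tr(\rho_sa)$, where $s$ runs over the spectrum of $A$, $\rho_s\geq0$, and $\Tr(\rho_s)=\E_A(g)(s)\leq1$. For a uniformly distributed rank one projection $f$, the mean of $\Tr(\rho_sf)^2$ is
\[
\frac{\Tr(\rho_s)^2+\Tr(\rho_s^2)}{k(k+1)}\leq\frac{2\Tr(\rho_s)}{k^2}.
\]
Integrating over $s$, we find a rank one projection $f$ with $\|\E_A(f)\|_2^2\leq2\tau(g)/k^2=2\tau(f)/k$. For large $k$ this contradicts~\eqref{E:lower}.
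\end{proof}

\subsection{Amenable algebras containing $A$}

Let $N\supset A$ be amenable. Put $\HH=L^2(\langle M,e_N\rangle,\Tr)$ and $\xi=e_N$. The vector $\xi$ commutes with $N$, and for $a\in M$ we have
\begin{equation}\label{E:xi}
\|a\xi\|=\|\xi a\|=\|a\|_2,\qquad\|a\xi-\xi a\|=\sqrt2\,\|a-\E_N(a)\|_2.
\end{equation}
Suppose that $g_0,g_1,g_2\in A$ are mutually orthogonal nonzero projections, and that $w_1,w_2\in N$ satisfy $w_i^*w_i=g_0$ and $w_iw_i^*=g_i$.

Choose a sequence of rounds $n\to\infty$ whose tasks satisfy $p_i\to g_i$ and $x_i\to w_i$ in $\|\cdot\|_2$. From here on, $o(1)$ refers to this sequence, and we suppress $n$ from the notation for the objects of round $n$.

Since $B_n\subset N$, Lemma~\ref{L:approx} shows that the infimum in (a) is at most $\sum_i\|x_i-w_i\|_2$. Hence $\tilde x_i\to w_i$. As $w_i\xi w_i^*=g_i\xi$, we get
\begin{equation}\label{E:transport}
\|\tilde x_i\xi\tilde x_i^*-p_i\xi\|=o(1).
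\end{equation}

\begin{Lemma}\label{L:force}
For $i=1,2$ and each atom $r\leq p_i$ of $B_n$, there is a vector $\zeta_r\in\HH^{F\vee Q_i}$ with $\|\zeta_r\|\leq1$, such that
\[
\sum_{r\leq p_i}\|r\xi-r\zeta_r\|^2=o(1).
\]
\end{Lemma}
\begin{proof}
Let $c_j$ be the atoms of $C_r$. They are minimal projections of $K_r$, and they commute with $\xi$. Since $\HH=L^2(K_r)\otimes\HH^{K_r}$, we can write $c_j\xi=c_j\zeta_j$ with $\zeta_j\in\HH^{K_r}$. By~\eqref{E:xi}, each $\zeta_j$ is a unit vector. Let $\zeta_r$ be their mean.

For $c\in C_r$, write $c^\circ=c-\tau(c)\tau(r)^{-1}r$. The vector
\[
\eta_r=r\xi-r\zeta_r=\sum_jc_j^\circ\zeta_j
\]
lies in $r\HH r$ and is orthogonal to $r\zeta_r$. Let $\Pi$ be the orthogonal projection on $\HH$ given by $\Pi(\eta)=\sum_{f\in\mathcal P}f\eta f$. The $\zeta_j$ commute with $\tilde x_i$ and with $\mathcal P$. So Lemma~\ref{L:groth} and~\eqref{E:pave} give
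\[
\|\Pi(\tilde x_i^*\eta_r\tilde x_i)\|=\Big\|\sum_j\Big(\sum_{f\in\mathcal P}f\tilde x_i^*c_j^\circ\tilde x_if\Big)\zeta_j\Big\|\leq8\sqrt\mu.
\]

Put $\eta=\sum_{r\leq p_i}\eta_r$. Then $\|\Pi(\tilde x_i^*\eta\tilde x_i)\|\leq8\sqrt\mu\dim B_n=8/n$. Since $\mathcal P\subset N$, we have $\Pi(p_0\xi)=p_0\xi$. Using~\eqref{E:transport}, we obtain
\[
\sum_{r\leq p_i}\|\eta_r\|^2=\langle\eta,p_i\xi\rangle=\langle\Pi(\tilde x_i^*\eta\tilde x_i),p_0\xi\rangle+o(1)=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Propositions~\ref{P:disjoint} and~\ref{P:structure}, it remains to consider an amenable ${\rm II}_1$ factor $N_1$ with $Az\subset N_1\subset zMz$, where $z\in A$ is a nonzero projection. We show that no such factor exists if $M$ is not amenable, and that $N_1=zMz$ if $M$ is amenable.

Put $N=N_1\oplus Az^\perp$. Choose three orthogonal nonzero projections $g_0,g_1,g_2\in Az$ of equal trace. They are equivalent in $N$, so Lemma~\ref{L:force} applies. Write $\zeta^{(i)}=\sum_{r\leq p_i}r\zeta_r$, so that $\zeta^{(i)}=p_i\xi+o(1)$.

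\medskip
\emph{Case 1: $M$ is not amenable.} The vector $\zeta^{(2)}$ commutes with $Q_2$, and so does $b=\tilde x_1\tilde x_2^*\in F$. Since $b\to w_1w_2^*\in N$, we have
\[
p_1\xi=b\,\zeta^{(2)}b^*+o(1).
\]
By the choice of $Q_2$ and~\eqref{E:xi}, it follows that $\|[u,p_1\xi]\|=o(1)$. The atoms $r$ of $B_n$ commute with $u$ and $\xi$. Therefore
\[
\sum_{r\leq p_1}\big(\|r\xi-r\zeta_r\|^2+\|[ur,\xi]\|^2\big)=o(1),
\qquad\text{while}\quad\sum_{r\leq p_1}\tau(r)\to\tau(g_1)>0.
\]
So in each round we can pick an atom $r\leq p_1$ whose term in the first sum is $o(1)\tau(r)$.

For $a$ in the unit ball of $r(F\vee Q_1)r$, we have $\|[a,\xi]\|\leq2\|r\xi-r\zeta_r\|$. Consider the amenable subalgebra $rNr$ of
\[
rMr\cong rFr\otimes(F'\cap M),
\]
with the normalized trace. By~\eqref{E:xi}, it contains both $1\otimes u$ and the unit ball of $rFr\otimes Q_1$ up to $o(1)$ in trace norm. For late rounds this contradicts Proposition~\ref{P:gap}.

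\medskip
\emph{Case 2: $M$ is amenable.} By (a), we now have $\E_F(a)\to a$ in $\|\cdot\|_2$ for every $a\in M$. Choose a unitary $w\in g_1Ng_1$ that exchanges two halves of $g_1$ lying in $A$. Then $\E_A(w)=0$. We proved mixing for all bounded weakly null sequences, so
\[
\epsilon_m=\sup_{c\in(A)_1}\big\|\E_A\big(w(c-\E_{B_m}(c))w^*\big)\big\|_2\longrightarrow0.
\]

Fix $m$. Put $\tilde w=\E_F(w)$, $\zeta=\zeta^{(1)}$ and $\zeta'=\sum_{r\leq p_1}\E_{B_m}(r)\zeta_r$. The vector $\zeta$ lies in $L^2(B_n)\otimes\HH^F$, and $\zeta'$ is its orthogonal projection onto $L^2(B_m)\otimes\HH^F$. Lemma~\ref{L:groth}, applied to
\[
T(c)=\E_{B_n}\big(\tilde w(c-\E_{B_m}(c))\tilde w^*\big),\qquad c\in B_np_1,
\]
gives $|\langle\tilde w(\zeta-\zeta')\tilde w^*,\zeta\rangle|\leq2\epsilon_m+o(1)$. Since $w\xi w^*=g_1\xi$, we find
\[
\tau(g_1)=|\langle\tilde w\zeta\tilde w^*,\zeta\rangle|+o(1)\leq\|\zeta'\|\|\zeta\|+2\epsilon_m+o(1).
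\]
Also $\|\zeta\|^2=\tau(g_1)+o(1)$. Hence $\|\zeta-\zeta'\|^2=\|\zeta\|^2-\|\zeta'\|^2\leq4\epsilon_m+o(1)$.

Write $\zeta'=\sum_ss\,\zeta'_s$, where $s$ runs over the atoms of $B_m$ and $\zeta_s'$ lies in the unit ball of $\HH^F$. As $\E_F(a)\to a$ $*$-strongly, every weak limit point of $\zeta_s'$ commutes with $M$. So $g_1\xi$ is within $2\sqrt{\epsilon_m}$ of $L^2(B_m)\otimes\HH^M$. Letting $m\to\infty$, we see that $g_1\xi\in L^2(g_1Mg_1)\otimes\HH^M$.

This vector commutes with the factor $g_1Ng_1$, which contains the masa $Ag_1$ and is therefore irreducible in $g_1Mg_1$. It follows that $g_1\xi=g_1\zeta_0$ for some $\zeta_0\in\HH^M$. Thus $\xi$ commutes with $g_1Mg_1$, and~\eqref{E:xi} gives $g_1Mg_1\subset N_1$. As $N_1$ is a factor, $N_1=zMz$.

\medskip
This proves the decomposition in the theorem. If $M$ is not amenable, then $z_i=0$ for all $i\geq1$, which is statement 1. If $M$ is hyperfinite and $N$ is a subfactor with $N\cap A$ diffuse, then $z_i=1$ for some $i\geq1$, which is statement 2.
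\end{proof}

\section{Further results and examples}\label{S:further}

A von Neumann algebra with a weakly dense exact $C^*$-subalgebra is weakly exact \cite{Ki,BO}. Countable linear groups are exact~\cite{GHW}. Exactness is preserved by minimal tensor products and by reduced crossed products with exact groups. Theorem~\ref{T:main} therefore has the following consequence.

\begin{Corollary}
Let $\Gamma$ be a countable nonamenable exact group. Each of the following factors has a mixing masa with the amenable absorption property:
\begin{enumerate}
\item $L(\Gamma)$, if $\Gamma$ is i.c.c.;
\item $L^\infty(X)\rtimes\Gamma$, for any free ergodic measure preserving action on a standard probability space;
\item any tensor product of such factors, and its tensor product with the hyperfinite ${\rm II}_1$ factor $R$.
\end{enumerate}
\end{Corollary}

This applies, for instance, to $L(SL_3(\mathbb Z))$, to $L(\mathbb F_2)\bar\otimes L(\mathbb F_2)$ and to $L(\mathbb F_2)\bar\otimes R$. A tensor product of two masas is never mixing or absorbing. So in the last two examples our masas are necessarily different from product masas such as those of~\cite{Sh}.

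Taking a self-adjoint generator of $A$, we see that Kadison's question fails in a hereditary way.

\begin{Corollary}
Every separable weakly exact ${\rm II}_1$ factor $M$ contains a self-adjoint operator $h$ with continuous distribution and the following property. If $f$ is a bounded real Borel function and $f(h)$ has continuous distribution, then $f(h)$ lies in no proper hyperfinite subfactor of $M$.
\end{Corollary}

In the hyperfinite case we obtain a strong generation property.

\begin{Corollary}
Let $A\subset R$ be the masa of Theorem~\ref{T:main}, and let $A_0\subset A$ be diffuse. If $x\in R\setminus A$, then $A_0$ and $x$ generate an algebra containing a nonzero corner of $R$. If $x$ commutes with no projection of $A$ other than $0$ and $1$, then $A_0$ and $x$ generate $R$.
\end{Corollary}
\begin{proof}
Apply the theorem to the algebra $N$ generated by $A_0$ and $x$. Since $x\notin A$, we have $z_0\neq1$. The projections $z_i$ lie in $A$ and commute with $x$, which gives the second statement.
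\end{proof}

\begin{Remark}
The partition $B_1$ was arbitrary, so $A$ can be chosen to contain any given partition. The hypothesis that $N\cap A$ is diffuse cannot be dropped, because every finite dimensional subalgebra lies in a proper hyperfinite subfactor.
\end{Remark}

\begin{Remark}
We do not know whether Theorem~\ref{T:main} holds without weak exactness. The theorem also concerns one specially constructed masa. It does not say that all maximal amenable subalgebras of $M$ are absorbing, and this is false for tensor products.
\end{Remark}

\end{document}
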